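# Brauer groups of arithmetic surfaces are symplectic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a regular two-dimensional scheme, proper over $\mathbb Z$. We prove that the Artin–Tate pairing on the Brauer classes of $X$ that vanish at all real points is alternating, and that it is nondegenerate modulo divisible elements. Alternation was known for surfaces over finite fields. We also determine the contribution of the real points to the order of the Brauer group. Finally we prove a converse: every finite abelian group $A\times A$ occurs, over $\mathbb Z$ and over each finite field.

## 1. Introduction

A *surface* is a regular connected scheme of dimension 2, proper over $\mathbb Z$. It is either smooth and projective over a finite field, or flat over $\mathbb Z$. In the second case we call it *arithmetic*. For a torsion group $B$, let $B(\ell)$ be its $\ell$-primary part and $B_{\rm nd}$ its quotient by the maximal divisible subgroup.

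### Known results

Over a finite field of characteristic $p$, Artin–Tate [Ta] and Milne [M1] constructed a nondegenerate skew-symmetric pairing on $\operatorname{Br}(X)_{\rm nd}$. Tate asked whether it is alternating.

- Zarhin [Za] constructed a nondegenerate alternating pairing on $\operatorname{Br}(X)_{\rm nd}(2)$ when $p\ne2$, $\bar X$ lifts to characteristic 0, and $\mathrm{NS}(\bar X)(2)=0$.
- Urabe [Ur] proved that the order is a square when $p\neq2$. Liu–Lorenzini–Raynaud [LLR] proved this for all $p$ when $\operatorname{Br}(X)$ is finite.
- Tate's question was answered affirmatively by Feng [Fe] for $p\ne2$ and by Carmeli–Feng [CF] for $p=2$. These papers also treat higher Brauer groups of varieties of even dimension.

Less is known for an arithmetic surface over the integers of a number field $K$. When there is a section, the Cassels–Tate pairing applies. In general, Saito [S2] constructed a nondegenerate *skew-symmetric* pairing on $\operatorname{Br}(X)_{\rm nd}(\ell)$, provided $\ell$ is odd or $K$ is totally imaginary; see also Sato [St, §1.2]. If $K$ is totally imaginary and $\operatorname{Br}(X)$ is assumed finite, its order is a square, by Geisser [Ge] and Poonen–Stoll [PS]. The arithmetic Wu formula of Carmeli–Shusterman–Zehavi [CSZ] extends Feng's main tool to arithmetic bases, but only to those on which 2 is invertible.

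### New results

Put
$$\operatorname{Br}_+(X)=\{\alpha\in\operatorname{Br}(X):\ \alpha(z)=0\text{ for all }z\in X(\mathbb R)\}.$$
This is all of $\operatorname{Br}(X)$ when $X(\mathbb R)=\emptyset$. The construction of Artin and Tate defines a pairing on it (§2).

**Theorem 1.** *For every surface $X$, the Artin–Tate pairing on $\operatorname{Br}_+(X)$ is alternating, and its kernel is the maximal divisible subgroup. Hence for every prime $\ell$, including $\ell=2$, the group $\operatorname{Br}_+(X)_{\rm nd}(\ell)$ has the form $A\times A$ with $A$ finite.*

The arithmetic case is new. It requires no section, no finiteness assumption, and no condition on the reduction or on the real places. The same proof recovers the surface case of the theorems of Feng and Carmeli–Feng, without Steenrod operations or prismatic cohomology.

**Theorem 2.** *Let $X$ be an arithmetic surface with $\operatorname{Br}(X)(2)$ finite. Let $s$ be the number of components of $X(\mathbb R)$, and $\rho$ the dimension of the image of $w_1:\operatorname{Pic}(X)\to H^1(X(\mathbb R),\mathbb Z/2)$. Then $[\operatorname{Br}(X):\operatorname{Br}_+(X)]=2^{s-\rho}$. Thus $|\operatorname{Br}(X)(2)|$ is a square if and only if $s\equiv\rho\pmod 2$.*

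For example, let $X$ be a regular proper model of $x^2+y^2=3z^2$. Then $\operatorname{Br}(X)$ consists of the four quaternion classes over $\mathbb Q$ unramified outside $\{2,3,\infty\}$, modulo $(-1,3)$. It has order 2, so the condition at real points in Theorem 1 cannot be dropped.

**Theorem 3.** *Let $A$ be a finite abelian group. Over every finite field there is a smooth projective geometrically connected surface with $\operatorname{Br}(X)\cong A\times A$. There is also an arithmetic surface with $\operatorname{Br}_+(X)\cong A\times A$.*

So the finite groups that occur as Brauer groups of surfaces over a given $\mathbb F_q$ are exactly the groups $A\times A$. To my knowledge Theorems 2 and 3 are also new.

**Method.** We express the pairing by tame symbols on the generic fibre of a fibration. The formula combines Deligne's pairing of line bundles [De] with the Albanese–Picard description of the Cassels–Tate pairing in [PS]. By Arbarello–De Concini–Kac [ACK], who follow Tate's treatment of residues, the tame symbol is a commutator in a central extension of the idele group. Associativity in this extension gives a cochain for which every local term of $\langle\alpha,\alpha\rangle$ vanishes.

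Throughout, $\pm$ denotes a sign that depends only on conventions.

## 2. The pairing

### Set-up

We use a proper flat map $\pi:X\to S$ whose generic fibre $C$ is a smooth geometrically connected curve over the function field $K$ of $S$.

If $X$ is arithmetic, take $S=\operatorname{Spec}H^0(X,\mathcal O_X)$. Over a finite field, $X$ has a smooth very ample divisor [Po]. A pencil containing it gives such a map to $\mathbb P^1$ after blowing up. Blowing up changes neither the Brauer group nor its pairing.

Let $k$ be a separable closure of $K$ and $G=\operatorname{Gal}(k/K)$. For each place $v$ fix a decomposition group $G_v$, with fixed field $K_v$, and put $C_v=C\otimes K_v$. For finite $v$, let $\mathcal O_v\subset K_v$ be the henselian valuation ring. By Greenberg approximation, triviality of a Brauer class or of a torsor under an abelian variety can be tested over $K_v$ or over its completion $\widehat K_v$.

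We use the following standard facts.

**(F1)** $R^i\pi_*\mathbb G_m=0$ for $i\ge2$, and $\operatorname{Br}(X_{\mathcal O_v})=0$. For $V\subset S$ open and nonempty, $\operatorname{Br}(X_V)$ is the kernel of $\operatorname{Br}(C)\to\prod_{v\in V}\operatorname{Br}(C_v)$. See [Gr, §3] and [M2, Lemma 2.6].

**(F2)** $H^3(G,k^*)=0$, and $H^3(V,\mathbb G_m)=0$ for $V\ne S$. Also $H^3_c(V,\mathbb G_m)=\mathbb Q/\mathbb Z$, and the boundary map from $\bigoplus_{v\notin V}\operatorname{Br}(K_v)$ is the sum of the invariants [M3, II.2]. Here $R\Gamma_c(V,-)$ is the fibre of $R\Gamma(V,-)\to\bigoplus_{v\notin V}R\Gamma(G_v,-)$, with Tate cohomology at the infinite places.

**(F3)** Let $K$ be a number field. If $\beta\in\operatorname{Br}(C_v)$ has value $\beta(L)=0$ in $\operatorname{Br}(K_v)$ for every $L\in\operatorname{Pic}(C_v)$, then $\beta=0$. Over $\widehat K_v$ this is due to Lichtenbaum [Li] and Witt [Wi]. It passes to $K_v$ because algebraic points are dense and evaluation is locally constant.

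By (F1) and (F3),
$$B:=\operatorname{Br}_+(X)=\ker\Big(\operatorname{Br}(C)\to\prod_{\text{all }v}\operatorname{Br}(C_v)\Big).$$
Put $T=R\pi_*\mathbb G_m$. It lies in degrees 0 and 1. So at an infinite place, the map from its ordinary cohomology to its Tate cohomology is bijective in degree 2 and surjective in degree 1. We get an exact sequence
$$\bigoplus_{v\notin V}\operatorname{Pic}(C_v)\xrightarrow{\ \partial\ }H^2_c(V,T)\longrightarrow B\longrightarrow0.\tag{1}$$

### Definition

A class $b\in H^2_{\rm fl}(X_V,\mu_n)$ defines a morphism $\psi_b:T|_V\to\mathbb G_m[1]$ in two cases.

(a) *$n$ is invertible on $V$.* Let $\theta_b$ be the composite
$$R\pi_*\mu_n\xrightarrow{\cup b}R\pi_*\mu_n^{\otimes2}[2]\xrightarrow{\rm tr}\mu_n\to\mathbb G_m.$$
Put $\psi_b=\theta_b[1]\circ\delta$, where $\delta:T\to R\pi_*\mu_n[1]$ is the Kummer boundary.

(b) *$n=p^r$ with $p=\operatorname{char}K$.* Write $\nu(i)=W_r\Omega^i_{\log}$, so that $\nu(1)=\mathbb G_m/n$ and $b\in H^1(X_V,\nu(1))$. Let $\psi_b$ be the composite
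$$T\xrightarrow{\cup b}R\pi_*\nu(2)[1]\xrightarrow{\rm tr}\nu(1)\to\mathbb G_m[1].$$
This trace is the push-forward of Gersten resolutions, given by norm maps ([Mo], [JSS, §3]).

Let $\alpha,\beta\in B$ with $n\beta=0$. Choose a lift $\alpha_c\in H^2_c(V,T)$ of $\alpha$ and a lift $b$ of $\beta$, and set
$$\langle\alpha,\beta\rangle=\psi_b(\alpha_c)\in H^3_c(V,\mathbb G_m)=\mathbb Q/\mathbb Z.$$
Extend this additively over the primary components of $\beta$.

Over a finite field we may take $V=S$. By transitivity of traces the value is then $\pm\frac1n\operatorname{tr}_X(\delta\alpha\cup b)$, which is the pairing of Artin–Tate and Milne. Restricting $b$ to a smaller $V$ does not change this value. Independence of all choices in general follows from Proposition 7.

## 3. Ideles and determinants

In this section $K$ may be any field. Let $F=k(C)$. Let $I$ be the group of families $a=(a_z)$, indexed by the closed points of $C_k$, such that $a_z\in F^*$ and $a_z$ is independent of $z$ outside a finite set. Put $\operatorname{div}a=\sum\operatorname{ord}_z(a_z)\,z$ and $\deg a=\deg\operatorname{div}a$. Let $U=\ker(\operatorname{div})$, and embed $F^*$ diagonally in $I$. These are discrete $G$-modules, and
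$$F^*\cap U=k^*,\qquad I/F^*U=\operatorname{Pic}(C_k).$$

The tame symbol is the bimultiplicative antisymmetric pairing
$$(a,b)=\prod_zN_{k(z)/k}\Big(\big((-1)^{ij}\,b_z^{\,i}/a_z^{\,j}\big)(z)\Big),\qquad i=\operatorname{ord}_za_z,\quad j=\operatorname{ord}_zb_z.$$
For $u\in U$ and $D=\sum n_zz$, put $u(D)=\prod N_{k(z)/k}(u_z(z))^{n_z}$. Then $(a,u)=u(\operatorname{div}a)$.

The next lemma is a form of the construction in [ACK]. We prove it because we need equivariance and imperfect $k$.

**Lemma 4.** *There is a central extension $1\to k^*\to\hat I\to I\to1$ of discrete $G$-groups, with equivariant homomorphic sections over $F^*$ and over $U$, such that*
$$\hat a\,\hat b\,\hat a^{-1}\hat b^{-1}=(-1)^{\deg a\deg b}(a,b).\tag{2}$$

*Proof.* Write $H^0(D)=H^0(C_k,\mathcal O(D))$. For $D\le D'$ put $\Lambda(D,D')=H^0(\mathcal O(D')/\mathcal O(D))$. When $\deg D$ is large, the wedge product gives an isomorphism
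$$\det H^0(D)\otimes\det\Lambda(D,D')\xrightarrow{\sim}\det H^0(D').$$
These isomorphisms are transitive for $D\le D'\le D''$. Multiplication by $a\in I$ gives an isomorphism $a_*:\Lambda(D,D')\to\Lambda(D-\operatorname{div}a,D'-\operatorname{div}a)$.

A *lift* of $a$ is a family of isomorphisms
$$\hat a_D:\det H^0(D)\to\det H^0(D-\operatorname{div}a),$$
for all $D$ of large degree, such that $\hat a_{D'}(s\wedge\omega)=\hat a_D(s)\wedge a_*\omega$. We identify families that agree in large degree.

This condition is transitive, and the set of divisors of large degree is directed. So any one isomorphism $\hat a_D$ extends uniquely to a lift, and the lifts of $a$ form a $k^*$-torsor. Composition makes the set of all lifts a central extension $\hat I$. The group $G$ acts on it by transport of structure, with open stabilizers.

Lift $f\in F^*$ by the determinants of multiplication by $f$. Lift $u\in U$ by the scalars $u(D)$; this is a lift because $u$ has determinant $u(D'-D)$ on $\Lambda(D,D')$. Both sections are equivariant homomorphisms.

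Both sides of (2) are bimultiplicative and antisymmetric. For $b=u\in U$ the commutator is $u(D)/u(D-\operatorname{div}a)=(a,u)$, as required. For each $z$ choose $t_z\in I$ with a simple pole at $z$ and all other entries 1. The $t_z$ and $U$ generate $I$. For $a=b=t_z$, both sides of (2) equal 1.

For $z\ne z'$, write $\hat t_z(s)=s\wedge\omega$ and $\hat t_{z'}(s)=s\wedge\omega'$ on $\det H^0(D)$, with $\omega\in\det\Lambda(D,D+z)$ and $\omega'\in\det\Lambda(D,D+z')$. Then
$$\hat t_z\hat t_{z'}(s)=s\wedge\omega\wedge\omega',\qquad \hat t_{z'}\hat t_z(s)=s\wedge\omega'\wedge\omega.$$
The commutator is $(-1)^{\deg z\deg z'}$, and $(t_z,t_{z'})=1$. ∎

Elements of $F^*$ and $U$ have degree 0, so (2) has no sign when one argument lies in either group. In particular the symbol is trivial on $F^*\times F^*$ and on $U\times U$. From now on we write cochains in abelian groups additively.

Consider the complex, in degrees 0 and 1,
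$$P=[F^*\oplus U\to I],\qquad(f,u)\mapsto f-u.$$
The same definition gives a complex of presheaves on $C_{\text{ét}}$, whose sheafification resolves $\mathbb G_m$. It identifies $P$ with $R\Gamma(C_k,\mathbb G_m)$ in the derived category $D(G)$. Thus $H^1(G,P)=\operatorname{Pic}(C)$ and $H^2(G,P)=\operatorname{Br}(C)$.

Define $m:P\otimes P\to k^*[-1]$ by
$$(f,u)\otimes a\mapsto(f,a),\qquad a\otimes(g,w)\mapsto(a,w).$$
This is a chain map, because $(f-u,w)+(f,g-w)=0$.

An $i$-cochain in $P$ is a triple $x=(f,u,a)$ in $C^i(G,F^*)\oplus C^i(G,U)\oplus C^{i-1}(G,I)$. Its differential is
$$\Delta x=(df,\ du,\ f-u-da).$$
Its product with $y=(g,w,a')$ is
$$x\cdot y=a\cup w+(-1)^if\cup a',$$
where the cup products use the tame symbol. Expanding gives
$$d(x\cdot y)=-\big(\Delta x\cdot y+(-1)^ix\cdot\Delta y\big).\tag{3}$$

## 4. An alternating bracket

Let $K$ be global again. Put $\Omega=\big(\prod_v\operatorname{Br}K_v\big)/\operatorname{Br}K$. It contains $\big(\bigoplus_v\operatorname{Br}K_v\big)/\operatorname{Br}K=\mathbb Q/\mathbb Z$.

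Represent $\alpha,\beta\in B$ by 2-cocycles $x,y$. By (F2), $x\cdot y=d\varepsilon$ for some $\varepsilon\in C^2(G,k^*)$. On each $G_v$ write $x=\Delta x_v$. By (3), $\varepsilon+x_v\cdot y$ is a 2-cocycle on $G_v$. Define
$$[\alpha,\beta]=(\varepsilon+x_v\cdot y)_v\in\Omega.$$

There is an intrinsic description. View $\beta$ as a morphism $\mathbb Z\to P[2]$ in $D(G)$, and put
$$\varphi_\beta=m\circ(1\otimes\beta):P\to k^*[1].$$
Let $H^i_!(-)$ be the cohomology of the fibre of $R\Gamma(G,-)\to\prod_vR\Gamma(G_v,-)$, with ordinary cohomology at every place. Then $H^3_!(k^*)=\Omega$. The pair $(x,(x_v))$ represents a lift $\alpha_!\in H^2_!(P)$ of $\alpha$, and
$$[\alpha,\beta]=\pm\varphi_\beta(\alpha_!).$$
Since $\beta\in B$, the morphism $\varphi_\beta$ vanishes on every $G_v$. So the value does not depend on the lift, and the bracket is well defined and biadditive.

**Proposition 5.** *$[\alpha,\alpha]=0$ for all $\alpha\in B$.*

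*Proof.* Let $x=(f,u,a)$ represent $\alpha$, so that $df=du=0$ and $da=f-u$. We regard $F^*$-valued and $U$-valued cochains as $\hat I$-valued through the respective sections. Choose a continuous lift $\hat a_\sigma$ of $a_\sigma$. Define $\varepsilon_{\sigma,\tau}\in k^*$ by
$$\hat a_\sigma\cdot\sigma\hat a_\tau=\varepsilon_{\sigma,\tau}\,u_{\sigma,\tau}^{-1}\,\hat a_{\sigma\tau}\,f_{\sigma,\tau}.\tag{4}$$

*Step 1: $d\varepsilon=x\cdot x$.* We expand a triple product in two ways. In the first we move $f_{\sigma,\tau}$ to the right of $\sigma\tau\hat a_\rho$:
$$(\hat a_\sigma\,\sigma\hat a_\tau)\,\sigma\tau\hat a_\rho=\varepsilon_{\sigma,\tau}\,\varepsilon_{\sigma\tau,\rho}\,(f_{\sigma,\tau},\sigma\tau a_\rho)\;(u_{\sigma,\tau}u_{\sigma\tau,\rho})^{-1}\,\hat a_{\sigma\tau\rho}\,f_{\sigma\tau,\rho}f_{\sigma,\tau}.$$
In the second we move $\sigma u_{\tau,\rho}^{-1}$ to the left of $\hat a_\sigma$:
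$$\hat a_\sigma\,\sigma(\hat a_\tau\,\tau\hat a_\rho)=\sigma\varepsilon_{\tau,\rho}\,\varepsilon_{\sigma,\tau\rho}\,(a_\sigma,\sigma u_{\tau,\rho})^{-1}\;(\sigma u_{\tau,\rho}\,u_{\sigma,\tau\rho})^{-1}\,\hat a_{\sigma\tau\rho}\,f_{\sigma,\tau\rho}\,\sigma f_{\tau,\rho}.$$
Since $u$ and $f$ are cocycles, the factors following the tame symbols agree. Hence $d\varepsilon=a\cup u+f\cup a=x\cdot x$, and we may use this $\varepsilon$ to compute $[\alpha,\alpha]$.

*Step 2: every local term vanishes.* Fix $v$ and write $x_v=(g,w,c)$. On $G_v$ we have
$$f=dg,\qquad u=dw,\qquad a=g-w-dc.$$
Changing the lift $\hat a$ on $G_v$ changes $\varepsilon|_{G_v}$ by a coboundary. So we may choose a lift $\hat c$ of $c$ and take
$$\hat a_\sigma=\hat c\,w_\sigma^{-1}g_\sigma\,(\sigma\hat c)^{-1}.$$
Then
$$\hat a_\sigma\,\sigma\hat a_\tau=(g_\sigma,\sigma w_\tau)^{-1}\;\hat c\,u_{\sigma,\tau}^{-1}\,w_{\sigma\tau}^{-1}\,g_{\sigma\tau}\,f_{\sigma,\tau}\,(\sigma\tau\hat c)^{-1}.$$
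Move $u_{\sigma,\tau}^{-1}$ to the far left and $f_{\sigma,\tau}$ to the far right. Comparison with (4) gives
$$\varepsilon=-g\cup w-c\cup u-f\cup c.$$
Since $g\cup g=0$, we also have
$$x_v\cdot x=c\cup u-g\cup a=c\cup u+g\cup w+g\cup dc.$$
The sum is $-dg\cup c+g\cup dc=-d(g\cup c)$, which is a coboundary. ∎

We record one more value. Suppose $\beta\in B$ is the image of $\gamma\in\operatorname{Br}(K)$, and take $y=(\gamma,\gamma,0)$. For $t\in k^*$ we have $(a,t)=t^{\deg a}$. The map $\sigma\mapsto\deg a_\sigma$ is a continuous homomorphism $G\to\mathbb Z$, hence zero. So $x\cdot y=0$ and we may take $\varepsilon=0$. Writing $x_v=(g_v,w_v,c_v)$, we get
$$[\alpha,\gamma]=\sum_v\deg(c_v)\operatorname{inv}_v\gamma.\tag{5}$$

## 5. The bracket is the Artin–Tate pairing

**Lemma 6.** *Let $b\in H^2_{\rm fl}(C,\mu_n)$ have image $\beta\in\operatorname{Br}(C)$. In both cases (a) and (b), $\psi_b=\pm\varphi_\beta$ as morphisms $P\to k^*[1]$ in $D(G)$.*

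*Proof in case (a).* First, $\psi_b$ depends only on $\beta$. Indeed, two lifts of $\beta$ differ by an integral combination of classes $c_1(z)$ of separable closed points. For $b=c_1(z)$, the map $\theta_b$ is restriction to $z$ followed by the norm. It therefore factors through $R\Gamma(C_k,\mu_n)\to R\Gamma(C_k,\mathbb G_m)$, and its composite with $\delta$ is zero.

Next we show that $\varphi_\beta=\pm\psi_{b'}$ for some $b'$. Let $Z=[\mathbb Ze_0\xrightarrow{n}\mathbb Ze_1]$, in degrees 0 and 1. Then $M=P\otimes Z$ represents $R\Gamma(C_k,\mu_n)$. The Kummer triangle consists of the inclusion $\delta:P[-1]\to M$ and the projection $\iota:M\to P$.

The chain map $Z\otimes Z\to\mathbb Z[-1]$ given by $e_1\otimes e_0\mapsto1$ and $e_0\otimes e_1\mapsto-1$ combines with $m$ to give
$$m_n:M\otimes M\to k^*[-2],\qquad m_n\circ(\delta\otimes1)=\pm\,m\circ(1\otimes\iota).$$
So $\chi_b=m_n\circ(1\otimes b):M\to k^*$ satisfies $\chi_b\circ\delta=\pm\varphi_\beta$. By Poincaré duality [De] and the identity $R\mathcal Hom(\mathbb Z/n,k^*)=\mu_n$, the map
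$$H^2(C,\mu_n)\to\operatorname{Hom}_{D(G)}(M,k^*),\qquad b'\mapsto\theta_{b'},$$
is bijective. Hence $\chi_b=\theta_{b'}$ for some $b'$. Let $\beta'$ be its Brauer class. It remains to show that $\beta'=\pm\beta$.

Extend scalars to $K'=K(C)$, with separable closure $k'\supset k$. The extension $k'/k$ is separable. Pull back a family $a\in I$ by assigning its constant value to the points of $C_{k'}$ lying over the generic point of $C_k$. This gives a map $P\to P'$ compatible with $m$. The induced map $M\to M'$ is a quasi-isomorphism. Therefore $\chi_b=\theta_{b'}$ and $\varphi_\beta=\pm\psi_{b'}$ remain true over $K'$.

Apply both morphisms to $\mathcal O(z)\in\operatorname{Pic}(C_{K'})$, where $z\in C(K')$ is the tautological point. Up to sign, this class is represented by $(0,0,t)$, where $t$ has a $K'$-rational uniformizer at $z$ and all other entries 1. If $y=(g,w,a')$ represents $\beta$ over $K'$, then
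$$(0,0,t)\cdot y=t\cup w=w_z(z).$$
This cocycle represents $\beta(z)$, because the chain map $P'\to k'^*$ given by $(g,w)\mapsto w_z(z)$ computes restriction to $z$. On the other side, $\psi_{b'}(\mathcal O(z))$ is the Brauer class of $\operatorname{tr}(c_1(z)\cup b')=z^*b'$, which is $\beta'(z)$.

So $\beta$ and $\pm\beta'$ agree in $\operatorname{Br}(K(C))$. Since $\operatorname{Br}(C)$ injects into this group, $\beta'=\pm\beta$.

*Proof in case (b).* The terms of $P$ have no $p$-torsion. So $P/n$ represents $R\Gamma(C_k,\nu(1))$, and $\beta$ is the Bockstein of $b\in H^1(G,P/n)$. For connected $W$ étale over $C$, the Gersten resolution of $\nu(2)$ has sections
$$\mathcal G(W)=\Big[\nu(2)(K(W))\to\bigoplus_{z\in W}K(z)^*/n\Big].$$
Its differential is given, up to sign, by the local tame symbols $(\ ,\ )_z$.

Define $P(W)\otimes P(W)/n\to\mathcal G(W)$ as follows. In degree 0, send $(f,u)\otimes(g,w)$ to $d\log f\wedge d\log g$. In degree 1, use the formulas for $m$, with the family of local symbols in place of the global symbol. This is a chain map, because
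$$(f,g)_z=(f-u,w)_z+(f,g-w)_z.$$
It is natural in $W$ and extends the product $\mathbb G_m\otimes\nu(1)\to\nu(2)$. Hence it computes the cup product.

The trace on $\mathcal G(C_k)$ is the product of the norms. So cup product followed by trace is $m$ modulo $n$. Since $m$ is defined integrally, it commutes with the Bockstein in the second variable. Composing with $k^*/n\to k^*[1]$ gives $\psi_b=\pm\varphi_\beta$. ∎

**Proposition 7.** *For $\alpha,\beta\in B$, the bracket $[\alpha,\beta]$ lies in $\mathbb Q/\mathbb Z$ and equals $\pm\langle\alpha,\beta\rangle$, for all choices made in §2.*

*Proof.* We may assume $V\ne S$. For a complex $N$ on $V$, let $\tilde H^i(N)$ be the cohomology of the fibre of
$$R\Gamma(V,N)\to\prod_{v\in V}R\Gamma(\mathcal O_v,N)\times\prod_{v\notin V}R\Gamma(K_v,N).$$
There are natural maps $H^i_c(V,N)\leftarrow\tilde H^i(N)\to H^i_!(N_k)$, where $N_k$ is the generic stalk. By (F1), $\alpha$ lifts to $\tilde\alpha\in\tilde H^2(T)$. Let $\alpha_c$ and $\alpha_!$ be its two images.

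Since $\operatorname{Br}(\mathcal O_v)=0$ and $H^3(V,\mathbb G_m)=0$, the group $\tilde H^3(\mathbb G_m)$ is a quotient of $\bigoplus_{v\notin V}\operatorname{Br}(K_v)$. Both of its maps, to $H^3_c(V,\mathbb G_m)$ and to $\mathbb Q/\mathbb Z\subset\Omega$, are the sum of the invariants. Applying them to $\psi_b(\tilde\alpha)$ and using Lemma 6 gives
$$\psi_b(\alpha_c)=\pm\varphi_\beta(\alpha_!)=\pm[\alpha,\beta].$$
By (1), another lift $\alpha_c$ differs from this one by local classes. These are killed by $\psi_b$, because $\varphi_\beta$ vanishes on each $G_v$. ∎

Propositions 5 and 7 show that the Artin–Tate pairing is alternating on every surface.

## 6. Proofs of Theorems 1 and 2

Over a finite field the kernel of the pairing is known [Ta, M1]. So let $K$ be a number field. Given $n$, choose $V\neq S$ such that $n$ is invertible on $V$ and $\pi$ is smooth over $V$. The group $H=H^2(X_V,\mu_n)$ is finite.

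For $y\in H^2_c(V,T)$, define a character of $H$ by $\lambda_y(b)=\psi_b(y)$. For $L=(L_v)$ as in (1), the projection formula gives
$$\lambda_{\partial L}(b)=\pm\sum_{v\notin V}\operatorname{inv}_v\beta(L_v),\tag{6}$$
where $\beta$ is the Brauer class of $b$.

**Lemma 8.**

(i) *If $\lambda_y=0$, then $y\in nH^2_c(V,T)$.*

(ii) *Let $\Sigma$ be a set of places outside $V$, and let $H_\Sigma$ be the kernel of $H\to\bigoplus_{v\in\Sigma}\operatorname{Br}(C_v)$. Every character of $H/H_\Sigma$ is $\lambda_{\partial L}$ for some $L$ supported on $\Sigma$.*

*Proof.* (i) Artin–Verdier duality [M3, II.3.1] says that for a bounded constructible complex $N$, the finite groups $H^3_c(V,N)$ and $\operatorname{Hom}_{D(V)}(N,\mathbb G_m)$ are dual. For $N=R\pi_*\mu_n$, Poincaré duality identifies the second group with $H$, through $b\mapsto\theta_b$. So $\lambda_y=0$ implies $\delta y=0$. Now use the Kummer sequence.

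(ii) By (6) and (F3), the characters $\lambda_{\partial L}$ form a group whose common kernel is $H_\Sigma$. Since $H$ is finite, they are all the characters of $H/H_\Sigma$. ∎

**Proof of Theorem 1.** Suppose $\alpha$ is orthogonal to $B[n]$. Let $\Sigma$ consist of all places outside $V$. Elements of $H_\Sigma$ map into $B[n]$, so $\lambda_{\alpha_c}$ kills $H_\Sigma$. By Lemma 8, $\alpha_c-\partial L\in nH^2_c(V,T)$ for some $L$. By (1), $\alpha\in nB$.

Thus the kernel of the pairing lies in $\bigcap_nnB$. The reverse inclusion holds because $B$ is torsion. Each $B[n]$ is finite, being a subquotient of $H$. So $\bigcap_nnB$ is the maximal divisible subgroup, and each $B_{\rm nd}(\ell)$ is finite. A finite abelian group with a nondegenerate alternating pairing has the form $A\times A$. ∎

**Proof of Theorem 2.** Evaluation on the real components gives a map $\operatorname{Br}(X)\to(\mathbb Z/2)^s$ with kernel $B$. Call its image $R$.

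An element $L_\infty\in\bigoplus_{v\text{ real}}\operatorname{Pic}(C_v)$ defines a character of $(\mathbb Z/2)^s$, by summing over the real points of a divisor. This character is $w_1(L_\infty)$, and every character arises in this way. It suffices to show that the annihilator of $R$ is $w_1(\operatorname{Pic}X)$.

Global line bundles annihilate $R$, by (F1) and the reciprocity law for $\operatorname{Br}(K)$.

Conversely, suppose $L_\infty$ annihilates $R$. Let $2^e$ kill $B(2)$, and take $n=2^{e+1}$. Let $\Sigma$ be the set of finite places outside $V$. By (F1), $H_\Sigma$ maps into $\operatorname{Br}(X)$, so $\lambda_{\partial L_\infty}$ kills $H_\Sigma$. By Lemma 8 we can add components at $\Sigma$ to $L_\infty$ and obtain $L$ with $\partial L=ny$ for some $y$.

The image of $y$ in $B$ is killed by $n$, hence by $2^e$. So $2^ey=\partial L'$ for some $L'$, and $\partial(L-2L')=0$. By the definition of $H_c$, the element $L-2L'$ comes from $\operatorname{Pic}(X_V)$, up to norms from $C_k$ at the infinite places. Norms and doubles have trivial $w_1$, and line bundles on $X_V$ extend to $X$. Hence $w_1(L_\infty)\in w_1(\operatorname{Pic}X)$.

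Thus $|R|=2^{s-\rho}$. The last assertion follows from Theorem 1. ∎

## 7. Proof of Theorem 3

Let $K=\mathbb F_q(t)$ or $\mathbb Q$. We construct a genus one curve $C/K$ with $B\cong A\times A$. A regular proper model of $C$ over $\mathbb P^1_{\mathbb F_q}$ or $\operatorname{Spec}\mathbb Z$ is then the required surface.

Write $A=\bigoplus_{i=1}^r\mathbb Z/n_i$, and put $N=n_{r+1}=|A|^2$.

### Step 1: an elliptic curve

We need $E/K$ with $E(K)=0$ and trivial Tate–Shafarevich group, and with $E$ ordinary if $\operatorname{char}K>0$.

Over $\mathbb Q$, take $y^2+y=x^3-x^2-7820x-263580$. It has conductor 11, analytic rank 0, no torsion, and analytic Tate–Shafarevich order 1. The full Birch–Swinnerton-Dyer formula is known for it [CM].

Over $\mathbb F_q(t)$, take $y^2+xy=x^3+t$. Its $j$-invariant $-1/(t+432t^2)$ is nonconstant, so it is ordinary. The curve $E\setminus\{0\}$ is the generic fibre of a map $\mathbb A^2\to\mathbb A^1$. Hence $E(K)=\operatorname{Pic}(E\setminus\{0\})=0$. The Tate–Shafarevich group is the Brauer group of the associated elliptic surface [Gr, §4]. It vanishes because that surface is birational to $\mathbb P^2_{\mathbb F_q}$.

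The Cassels–Tate exact sequence (see [GT] for the $p$-part) and local Tate duality now give
$$H^1(K,E)\xrightarrow{\sim}\bigoplus_vH^1(\widehat K_v,E),\qquad H^1(\widehat K_v,E)=\operatorname{Hom}_{\rm cts}(E(\widehat K_v),\mathbb Q/\mathbb Z).\tag{7}$$

### Step 2: a torsor

For $j=1,\dots,r+1$ we choose distinct finite places $v_j$, cocycles $\xi_j:G\to E(k)$, and points $Q_j\in E(k)$ with $n_j\xi_j=dQ_j$. We require two properties.

1. The class of $\xi_j$ has order $n_j$ at $v_j$ and is trivial at all other places.
2. For $i<j$, the cocycle $\xi_i$ vanishes on $G_{v_j}$, and the point $Q_i\in E(K_{v_j})$ is orthogonal to $\xi_j$ under local duality.

Suppose the choices have been made for $i<j$. Take a finite normal extension $K_1/K$, possibly inseparable, over which all geometric $N$-torsion points and all $N$-division points of the $Q_i$ are rational. Enlarge it so that these $\xi_i$ vanish on $\operatorname{Gal}(k/K_1\cap k)$.

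Choose a new place $v_j$ of good reduction that splits completely in $K_1\cap k$. Require $v_j\nmid N$ over $\mathbb Q$, and ordinary reduction over $\mathbb F_q(t)$. Reduction is then injective on geometric $N$-torsion points.

The places of $K_1$ above $v_j$ have the same finite residue field $\kappa$ as $v_j$. So $\bar E(\kappa)$ has an element of order $N$, and the reductions of the $Q_i$ lie in $N\bar E(\kappa)$. Choose a character of $\bar E(\kappa)$ of order $n_j$; it kills these reductions. Through (7) it defines the required $\xi_j$.

Let $C$ be the torsor with class $\xi=\sum_j\xi_j$, normalized so that $\xi$ is the class of $\operatorname{Pic}^1_C$. We use two theorems of Lichtenbaum [Li] (see [S1, §9] in characteristic $p$).

- For finite $v$, the kernel of $\operatorname{Br}(K_v)\to\operatorname{Br}(C_v)$ is cyclic, of the same order as $\xi$ at $v$. So it has order $n_j$ at $v_j$. At all other places $C$ has a point, and the kernel is zero.
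- The Hochschild–Serre obstruction $\operatorname{ob}:E(K_v)\subset\operatorname{Pic}(C_k)^{G_v}\to\operatorname{Br}(K_v)$ is, up to sign, the Tate pairing with $\xi$.

### Step 3: generators of $B$

For $j\le r$, let $e_j\in\operatorname{Br}(K)$ have invariant $1/n_j$ at $v_j$, invariant $-1/n_j$ at $v_{r+1}$, and invariant 0 elsewhere. The $e_j$ generate the group of classes in $\operatorname{Br}(K)$ whose image lies in $B$. We also write $e_j$ for the image.

*Claim.* For each $i\le r$ there is $\alpha_i\in B$, represented by a cocycle $(f,u,a)$ in which $a$ lifts $\xi_i$, such that $n_i\alpha_i$ lies in the span of $e_1,\dots,e_i$.

Since $H^3(G,k^*)=0$, there is a 2-cocycle $x=(f,u,a)$ with $a$ lifting $\xi_i$. Let $\alpha$ be its class, and lift $Q_i$ to $q\in I$. Then $n_ia-dq=g-w$ for some 1-cochains $g$ in $F^*$ and $w$ in $U$. Hence
$$n_ix-\Delta(g,w,-q)=(\gamma,\gamma,0)$$
for a 2-cocycle $\gamma$ in $k^*$, and $n_i\alpha$ is the image of $\gamma$.

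At each place, $\xi_i$ is a multiple of $\xi$. So $\alpha$ maps to zero in $H^1(K_v,\operatorname{Pic}C_k)=H^1(K_v,E)/\mathbb Z\xi$, and $\alpha|_{C_v}$ is the image of some $\gamma_v\in\operatorname{Br}(K_v)$. By (F1), almost all $\gamma_v$ vanish. The class $n_i\gamma_v-\gamma$ dies on $C_v$. So it is zero away from the places $v_j$, and it is killed by $n_j$ at $v_j$.

At $v=v_j$ with $j>i$ we can make it zero. There $a=g'-w'$ by property 2, and we choose $\gamma_v$ by
$$x-\Delta(g',w',0)=(\gamma_v,\gamma_v,0).$$
Then
$$(n_i\gamma_v-\gamma,\ n_i\gamma_v-\gamma,\ 0)=\Delta(g-n_ig',\ w-n_iw',\ -q).$$
This says that $n_i\gamma_v-\gamma=\pm\operatorname{ob}(Q_i)$, which vanishes by property 2.

Put $h=\sum_v\operatorname{inv}_v\gamma_v$. By reciprocity,
$$n_ih=\sum_{j\le i}\operatorname{inv}_{v_j}(n_i\gamma_{v_j}-\gamma).$$
This is killed by $|A|$, so $Nh=0$. Let $\gamma'\in\operatorname{Br}(K)$ have the invariants of the $\gamma_v$, except that $h$ is subtracted at $v_{r+1}$. Since $Nh=0$, the class $\alpha_i=\alpha-\gamma'$ lies in $B$. Moreover $n_i\alpha_i$ is the image of $\gamma-n_i\gamma'$, which is supported on $v_1,\dots,v_i,v_{r+1}$. This proves the claim.

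The $\alpha_i$ and $e_i$ generate $B$. Indeed, the image of an element of $B$ in $H^1(K,E)/\mathbb Z\xi$ is represented by a class that is everywhere locally a multiple of $\xi$. By (7), that class is a combination of $\xi_1,\dots,\xi_r$ modulo $\xi$. Subtracting the same combination of the $\alpha_i$ leaves a class coming from $\operatorname{Br}(K)$.

### Step 4: the group structure

Apply (5) to $\alpha_i$. The relation $a=g_v-w_v-dc_v$ gives $\xi_i=-\deg(c_v)\,\xi$ in $H^1(K_v,E)$. So $\deg c_{v_j}\equiv-\delta_{ij}\pmod{n_j}$ for $j\le r+1$. For $e_i$ in place of $\alpha_i$, the same degrees are $\equiv0$. Therefore
$$[\alpha_i,e_j]=-\delta_{ij}/n_j,\qquad[e_i,e_j]=0.\tag{8}$$

We now arrange $n_j\alpha_j=0$, by induction on $j$. Suppose $n_i\alpha_i=0$ for $i<j$. Then $[\alpha_i,\alpha_j]\in\frac1{n_i}\mathbb Z/\mathbb Z$. Adding multiples of $e_1,\dots,e_{j-1}$ to $\alpha_j$ makes all these brackets zero, and it preserves (8) and the claim. By Proposition 5, $[\alpha_j,\alpha_j]=0$ as well.

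Write $n_j\alpha_j=\sum_{i\le j}m_ie_i$. Pairing with $\alpha_i$ for $i\le j$ shows that $n_i\mid m_i$. So $n_j\alpha_j=0$.

The generators $\alpha_i,e_i$ now define a surjection $A\times A\to B$. It is injective by (8): pair a relation first with the $e_j$ and then with the $\alpha_j$. ∎

## References

[ACK] E. Arbarello, C. De Concini, V. Kac, *The infinite wedge representation and the reciprocity law for algebraic curves*, Proc. Sympos. Pure Math. 49 (1989).

[CF] S. Carmeli, T. Feng, *Prismatic Steenrod operations and arithmetic duality on Brauer groups*, arXiv:2507.13471.

[CM] B. Creutz, R. Miller, *Second isogeny descents and the Birch and Swinnerton-Dyer conjectural formula*, J. Algebra 372 (2012).

[CSZ] S. Carmeli, M. Shusterman, S. Zehavi, *Arithmetic Wu formulas and the generalized Hecke theorem*, arXiv:2606.06008.

[De] P. Deligne, *La formule de dualité globale*, SGA 4, Exposé XVIII.

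[Fe] T. Feng, *Étale Steenrod operations and the Artin–Tate pairing*, Compos. Math. 156 (2020).

[Ge] T. Geisser, *Comparing the Brauer group to the Tate–Shafarevich group*, J. Inst. Math. Jussieu 19 (2020).

[Gr] A. Grothendieck, *Le groupe de Brauer III*, in Dix exposés sur la cohomologie des schémas, 1968.

[GT] C. González-Avilés, K.-S. Tan, *A generalization of the Cassels–Tate dual exact sequence*, Math. Res. Lett. 14 (2007).

[JSS] U. Jannsen, S. Saito, K. Sato, *Étale duality for constructible sheaves on arithmetic schemes*, arXiv:0910.3759.

[Li] S. Lichtenbaum, *Duality theorems for curves over $p$-adic fields*, Invent. Math. 7 (1969).

[LLR] Q. Liu, D. Lorenzini, M. Raynaud, *On the Brauer group of a surface*, Invent. Math. 159 (2005); corrigendum, 214 (2018).

[M1] J. Milne, *On a conjecture of Artin and Tate*, Ann. of Math. 102 (1975); *Values of zeta functions of varieties over finite fields*, Amer. J. Math. 108 (1986).

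[M2] J. Milne, *Comparison of the Brauer group with the Tate–Šafarevič group*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[M3] J. Milne, *Arithmetic Duality Theorems*, 2nd ed., 2006.

[Mo] T. Moser, *A duality theorem for étale $p$-torsion sheaves on complete varieties over a finite field*, Compos. Math. 117 (1999).

[Po] B. Poonen, *Bertini theorems over finite fields*, Ann. of Math. 160 (2004).

[PS] B. Poonen, M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).

[S1] S. Saito, *Arithmetic on two dimensional local rings*, Invent. Math. 85 (1986).

[S2] S. Saito, *Arithmetic theory of arithmetic surfaces*, Ann. of Math. 129 (1989).

[St] K. Sato, *$p$-adic étale Tate twists and arithmetic duality*, Ann. Sci. ÉNS 40 (2007).

[Ta] J. Tate, *On the conjectures of Birch and Swinnerton-Dyer and a geometric analog*, Séminaire Bourbaki 306 (1966).

[Ur] T. Urabe, *The bilinear form of the Brauer group of a surface*, Invent. Math. 125 (1996).

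[Wi] E. Witt, *Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefkörper über reellem Funktionenkörper*, J. reine angew. Math. 171 (1934).

[Za] Yu. G. Zarhin, *The Brauer group of a surface over a finite field*, arXiv:1802.01776.
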